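# Compactification of complete Kähler manifolds with nonnegative bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Yau's compactification conjecture for Kähler manifolds of nonnegative sectional curvature in every dimension. For nonnegative bisectional curvature we prove it in dimensions at most three, and in all dimensions under a necessary finiteness condition on Betti numbers. No strict positivity of the bisectional curvature, curvature bound or volume growth condition is assumed. The method is the heat flow of Ni and Tam.

## 1. Results

Yau conjectured that a complete Kähler manifold with positive Ricci curvature is a Zariski open subset of a compact Kähler manifold [Y, Problem 71]. Liu and Zhu [LZ] recently gave counterexamples in every complex dimension $n\ge3$. We study the problem under nonnegative holomorphic bisectional curvature, written $BK\ge0$. Manifolds are connected, and $\rho$ denotes the Ricci form.

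The best previous positive results are these.

- Mok [M2] proved quasi-projectivity under positive Ricci curvature, maximal volume growth, quadratic curvature decay and $\int\rho^n<\infty$. See [LZ] for refinements by To and Liu.
- Liu [L] proved that $BK\ge0$ and maximal volume growth imply that the manifold is affine.
- Chen–Zhu and Datar–Pingali–Seshadri proved quasi-projectivity under bounded, strictly positive sectional curvature; see [DPS2]. Noncompact surfaces with strictly positive sectional curvature are $\mathbb C^2$ [DPS1].

The paper [DPS3] also reports announced proofs of Yau's uniformization conjecture, by its authors for $n=2$ and by OpenAI for all $n$. That conjecture assumes $BK>0$, so it does not cover the results below. I do not use those announcements.

**Theorem A.** Let $M$ be a complete Kähler $n$-manifold with $BK\ge0$. Its universal cover $\widetilde M$ is biholomorphic to a quasi-projective variety if and only if
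$$b_{2c}(\widetilde M)<\infty\quad\text{for }4\le 2c\le n.\tag{$*$}$$
If $\rho>0$ at one point, then $(*)$ is also necessary and sufficient for $M$ to be quasi-projective. In particular, Yau's conjecture holds in each of these cases:

1. the sectional curvature is nonnegative;
2. $BK\ge0$ and $n\le3$;
3. $BK\ge0$ and $M$ has finite homotopy type.

I do not prove that $(*)$ is automatic for $n\ge4$. The next two theorems are unconditional.

**Theorem B.** If $M$ is complete Kähler with $BK\ge0$, then $\pi_1(M)$ is finitely generated and virtually abelian, and $\int_M\rho^n<\infty$.

Thus Milnor's finite generation conjecture and the top-degree Yau–Yang conjecture hold in this class. Finiteness of $\pi_1$ and of $\int\rho^n$ was proved for $BK>0$ in [DPS3]. Yin [Yi] proved finiteness of the integral for $BK\ge0$ with pinched Ricci curvature.

**Theorem C.** The universal cover of a complete Kähler surface with $BK\ge0$ is biholomorphic to $\mathbb C^2$, $\mathbb C\times\mathbb P^1$, $\mathbb P^1\times\mathbb P^1$ or $\mathbb P^2$.

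**Method.** Ni and Tam [NT] showed that heat flow makes a semipositive $(1,1)$-form strictly positive unless the manifold splits. By linearity, this gain is uniform over all initial data. We deduce that the Ricci form has the slowest growth among closed positive currents, up to a constant factor. Its growth then replaces $\log r$ as the scale that defines algebraic functions.

Heat-flow multiplicity estimates originate with Ni [N]. The general compactification scheme is due to Mok [M2] and Demailly [D2].

## 2. Tools

Until §7, **$M$ is complete, noncompact, simply connected and nonflat, with irreducible holonomy and $BK\ge0$.**

Fix $o\in M$. Put $r=d(o,\cdot)$, $B_R=B(o,R)$ and $V(R)=\operatorname{vol}B_R$. Let $\omega$ be the Kähler form, and set
$$dd^c=i\partial\bar\partial,\qquad \Delta=\operatorname{tr}_\omega dd^c,\qquad P_t=e^{t\Delta}.$$
Let $H_t$ be the kernel of $P_t$. Write $K$ for the canonical bundle and $L=K^{-1}$, which has curvature $\rho$. A function, section or measure has *polynomial growth* if its mass on $B_R$ is $O(R^N)$ for some $N$.

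We use the standard consequences of $\mathrm{Ric}\ge0$ (see [LY, SC]):

- volume doubling and $V(R)\ge cR$ for $R\geq1$;
- two-sided Gaussian bounds, and $|\nabla H_t|\le Ct^{-1/2}H_{Ct}$;
- the weak Harnack inequality, and elliptic and parabolic $L^p$ mean value inequalities for every $p>0$;
- for positive heat solutions $\tau$ and $s<t$,
$$\tau_s(x)\le \tau_t(y)\,(t/s)^n e^{d(x,y)^2/(2(t-s))}.\tag{1}$$

Suppose $u\not\equiv-\infty$ is locally plurisubharmonic plus smooth, $\Delta u\ge-C(1+r)^N$, and $u^+$ has polynomial growth. Then $u$ and $\Delta u$ have polynomial growth, and
$$P_tu(o)=P_1u(o)+\int_1^tP_s(\Delta u)(o)\,ds.\tag{2}$$
Indeed, $u(x)+C'R^Ny^2$ is subharmonic on $B_{10R}\times\mathbb R$. The mean value and weak Harnack inequalities therefore bound $\int_{B_R}|u|$. Cutoffs with bounded Laplacian then bound the mass of $\Delta u$ and justify integration by parts against $H_t$.

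Let $\Box$ be the Dolbeault Laplacian. From [NT, Theorem 2.1, Lemma 2.2, Corollary 2.1 and Theorem 4.2] we use two facts.

**(NT1)** If a $(1,1)$-form solves $(\partial_t+\Box)\eta=0$, then $|\eta|$ is a heat subsolution. A bounded solution that is initially semipositive stays semipositive. For small $t>0$ its null spaces form a parallel distribution.

**(NT2)** $\int_{B_R}\operatorname{tr}\rho\le CV(R)/R$.

We also use the Hörmander–Demailly estimate on complete Kähler manifolds [D1].

**(H)** Let $E$ be a Hermitian holomorphic bundle and $\psi$ a quasi-plurisubharmonic weight. Suppose the curvature of $E$ plus $dd^c\psi$ is at least $\gamma\otimes\mathrm{Id}$ in Nakano's sense, where $\gamma\ge0$ is continuous. Let $\beta$ be a $\bar\partial$-closed $K\otimes E$-valued $(0,1)$-form. Then $\beta=\bar\partial v$ with
$$\int|v|^2e^{-\psi}\le\int|\beta|_\gamma^2e^{-\psi},$$
provided the right side is finite. Here $\gamma$ measures the $(0,1)$ index.

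Logarithmic weights give the usual consequence. Suppose $E$ is Nakano semipositive, and $G$ is a semipositive line bundle that is positive at $x$ and $y$. Then for large $k$, the $L^2$ holomorphic sections of $K\otimes E\otimes G^k$ realize all 1-jets at $x$ and $y$.

By Demailly–Skoda [DS], $E\otimes\det E$ is Nakano semipositive whenever $E$ is Griffiths semipositive. Taking $E=TM$ and $E=\Lambda^{n-1}TM$ shows that
$$TM\otimes L\quad\text{and}\quad T^*M\otimes L^n\quad\text{are Nakano semipositive.}\tag{3}$$

## 3. The Ricci form has minimal growth

For a closed positive $(1,1)$-current $\Theta$ of polynomial growth, put
$$\tau_t=P_t(\operatorname{tr}\Theta),\qquad w_t=\int_0^t\tau_s\,ds,\qquad\Theta_t=\Theta+dd^cw_t.$$

**Lemma 1.** For $t>0$, the form $\Theta_t$ is smooth, closed and semipositive, with trace $\tau_t$. For each ball $U\Subset M$ there is $c_U>0$, independent of $\Theta$, such that
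$$\Theta_1\ge c_U\Big(\int_U\operatorname{tr}\Theta\Big)\omega\quad\text{on }U.$$

*Proof.* Let $k_t(x,y)$ be the heat kernel of $\Box$ on $(1,1)$-forms. By (NT1), it preserves semipositivity and satisfies $|k_t|\le H_t$. The heat flow commutes with the trace.

Let $b\ne0$ be a semipositive form at $y$. The solution $k_{t+1/2}(\cdot,y)b$ is bounded and has positive trace. By (NT1) and irreducibility, it is positive definite for small $t>0$. It stays so, because $e^{-t\Box}(\chi\omega)=(P_t\chi)\omega$ for cutoffs $\chi$. Compactness now gives
$$k_1(x,y)b\ge c_U(\operatorname{tr}b)\,\omega\qquad(x,y\in\overline U,\ b\ge0).$$
It remains to prove that $\Theta_t$ equals $\widetilde\Theta_t=\int k_t(\cdot,y)\Theta(dy)$.

We have $\operatorname{tr}\Theta_t=\tau_t$. The Kähler identities give $-\Box\eta=dd^c\operatorname{tr}\eta$ for closed $(1,1)$-currents. Thus $\Theta_t$ and $\widetilde\Theta_t$ solve the same heat equation with the same initial value. Their difference $\zeta$, extended by zero to $t\le0$, is smooth by hypoellipticity. Put
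$$\xi=\partial_t\zeta=dd^c\tau_t+\Box\widetilde\Theta_t.$$

On a bounded time interval, $\tau_t$ and $|\widetilde\Theta_t|$ are at most $C(1+r)^Nt^{-N}$. The operators $\partial,\bar\partial$ and their adjoints commute with $\Box$. The local energy inequality, which involves no curvature, bounds their action on heat solutions in $L^2$. Apply it twice on parabolic cylinders of radius comparable to $\sqrt t$, and then apply the mean value inequality to the subsolution $|\xi|$. This gives
$$|\xi|\le C(1+r)^{N'}t^{-N'}.$$

Now apply the $L^p$ mean value inequality with $p<1/N'$ on unit cylinders crossing $t=0$. It gives a polynomial bound for $|\xi|$ that is uniform down to $t=0$. The maximum principle gives $\xi=0$, and hence $\zeta=0$. ∎

Define
$$T_\Theta(t)=\int_1^t\tau_s(o)\,ds,\qquad\mu(t)=T_\rho(t).$$
By (NT2), $\mu(t)=O(\sqrt t)$. We say that $\Theta$ has **finite degree** if it has polynomial growth and
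$$\deg\Theta:=\limsup_{t\to\infty}T_\Theta(t)/\mu(t)<\infty.$$

Inequality (1) gives
$$t\tau_t\le2^n(w_{2t}-w_t).\tag{4}$$
For $\Theta$ of finite degree, (4) and the heat kernel bounds imply, as $t\to\infty$,
$$\tau_t=O(t^{-1/2}),\qquad|\nabla\tau_t|=O(t^{-1})\quad\text{on compact sets}.\tag{5}$$
They also imply
$$\tau_1\le C(1+r)^{2n},\qquad\int_{B_R}\operatorname{tr}\Theta\le CV(R)/R\quad(R\ge1).\tag{6}$$

In particular $T_{\Theta_1}=T_\Theta+O(1)$. Also $\Theta_t\to0$ locally uniformly, and so locally smoothly by parabolic regularity. The periods of $\Theta_t$ do not depend on $t$, so $\Theta_1=d\lambda$ is exact. The connection $d-ia\lambda$ shows that, **for every real $a$, the form $a\Theta_1$ is the curvature of a Hermitian holomorphic line bundle.**

Fix a small coordinate ball $U$ centred at $o$, and write $m(\Theta)=\int_U\operatorname{tr}\Theta$.

**Lemma 2.** There is $C_0$ such that every finite-degree $\Theta$ with $m(\Theta)>0$ satisfies
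$$\mu(t)+\tfrac12\log t\le\frac{C_0}{m(\Theta)}T_\Theta(t)+O(1).$$
Consequently $\log t=O(\mu(t))$ and $m(\Theta)\le C_0\deg\Theta$.

*Proof.* We adapt the canonical-section argument of Chen–Zhu, as used in [NT, Lemma 4.2]. Let $G$ have curvature $a\Theta_1$, where $a=C_0/m(\Theta)$. Let $\psi=n\chi\log|z|^2$, where $\chi$ is a cutoff in $U$ equal to 1 near $o$. By Lemma 1, one choice of $C_0$ ensures
$$a\Theta_1+dd^c\psi\ge\tfrac a2\Theta_1$$
for all $\Theta$. Thus (H) gives a nonzero $L^2$ holomorphic section $s$ of $K\otimes G$.

We have $dd^c\log|s|^2\ge\rho-a\Theta_1$. By (2) and Jensen's inequality,
$$\mu(t)-aT_\Theta(t)-O(1)\le P_t\log|s|^2(o)\le\log\frac{C\|s\|_2^2}{V(\sqrt t)}\le-\tfrac12\log t+O(1).$$
Taking $\Theta=\rho_1>0$ gives $\log t=O(\mu)$. Dividing by $\mu$ then gives the last assertion. ∎

## 4. The function field

Call a Hermitian holomorphic bundle **moderate** if its Griffiths curvature is at most $\Xi_1\otimes\mathrm{Id}$ for some finite-degree current $\Xi$. Its *moderate sections* are its holomorphic sections of polynomial growth.

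Tensor products of moderate bundles are moderate. So are $T^*M$ and $K$, with $\Xi=0$. Let $\widehat L$ be $L$ with its metric multiplied by $e^{-w_1}$, where $w_1$ is formed from $\rho$. It has curvature $\rho_1>0$, so it is moderate. Its norm is at most that of $L$.

A nonzero section of a moderate bundle satisfies $dd^c\log|s|^2\ge-\Xi_1$. By (6), the mean value inequality applies on balls of radius $(1+r)^{-n}$. Hence mass growth $O(R^N)$ implies
$$|s|\le C(1+r)^{N+C(n)}.$$
The energy inequality then shows that $\nabla s$ has polynomial growth.

**Lemma 3.** Let $E$ be moderate, with current $\Xi$. The holomorphic sections with $|s|=O((1+r)^N)$ form a space of dimension at most
$$C\operatorname{rk}(E)\,(1+N+\deg\Xi)^n,$$
where $C$ depends only on $(M,o)$. The zero divisor of a nonzero moderate section of a line bundle has finite degree.

*Proof.* Put $\Theta=\Xi_1+dd^c\log|s|^2\ge0$. By (2),
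$$0\le T_\Theta=T_\Xi+P_t\log|s|^2(o)+O(1)\le T_\Xi+N\log t+O(1).\tag{7}$$
So $\deg\Theta\le\deg\Xi+CN$. Lelong's inequality gives $\operatorname{ord}_os\le Cm(\Theta)$. Lemma 2 therefore bounds the vanishing order, and counting jets bounds the dimension. For a line bundle, $\Theta\ge2\pi[\operatorname{div}s]$. ∎

Let $\mathcal K$ be the field of quotients $s/s'$ of moderate sections of a common line bundle. Let $A=\mathcal K\cap\mathcal O(M)$.

Applying (H) to $K\otimes\widehat L^k$ shows that $\mathcal K$ contains local coordinates at every point. It also shows that any two points are separated by an element of $\mathcal K$ that is holomorphic at both.

**Lemma 4.** $\mathcal K$ is the function field of a smooth projective $n$-fold $X$ with $b_1(X)=0$.

*Proof.* We use the Poincaré–Siegel argument. Let $f_i=s_i/s_0$, for $1\le i\le n$, be coordinates at $o$. Let $g=s/s'\in\mathcal K$, and suppose $1,g,\dots,g^{d-1}$ are independent over $\mathbb C(f)$. The sections
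$$s_0^k(s')^{d-1}f^\alpha g^j\qquad(|\alpha|\le k,\ j<d)$$
are then linearly independent. Lemma 3 gives $dk^n/n!\le C(C_fk+C_gd)^n$. Letting $k\to\infty$ bounds $d$ independently of $g$. By the primitive element theorem, $\mathcal K$ is finite over $\mathbb C(f)$.

Choose a smooth projective model $X$. The induced meromorphic map $\Phi:M\dashrightarrow X$ has generic rank $n$ and is given by moderate sections. By (7), $\Phi^*\omega_{FS}$ has finite degree.

If $\alpha$ is a holomorphic 1-form on $X$, then $\Phi^*\alpha$ is holomorphic on $M$. The subharmonic function $|\Phi^*\alpha|^2$ is at most $C\operatorname{tr}\Phi^*\omega_{FS}$. Its averages over large balls tend to zero by (6), so $\alpha=0$. ∎

Each $s_0^2df_i=s_0\nabla s_i-s_i\nabla s_0$ is moderate. Cramer's rule therefore gives the following.

**(R)** If $G$ is a moderate line bundle, and $\beta$ and $s\ne0$ are moderate sections of $T^*M\otimes G$ and $G$, then $\beta/s$ is the pullback of a rational 1-form on $X$.

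## 5. Divisors are principal

**Proposition 5.** The zero set $Z$ of a nonzero moderate section $s_Z$ of a line bundle has finitely many irreducible components. Each component is the divisor of an element of $A$.

*Proof.* Assume $Z\neq\emptyset$. We construct logarithmic 1-forms with prescribed residues, all lying in one finite-dimensional space.

*Step 1: approximate solutions.* Put $\Xi=2\pi[Z]$, and let $G$ have curvature $\Xi_1>0$. For some $k\ge2$, the bundle $Q=K\otimes L^n\otimes G^k$ has a nonzero $L^2$ holomorphic section $s$. Fix $k$ and $s$.

Let $D$ be a component of $Z$. Form $\tau_t,w_t,\Theta_t$ from $\Theta=2\pi[D]$. For fixed $b>0$ and large $t$, put
$$W=w_t+w_{2t}-2w_1,\qquad\varepsilon=b/\sqrt t\le1.$$
Then $dd^cW\ge\Theta_t-2\Xi_1$. By (4), $W\ge2^{-n}t\tau_t$.

By (3), we may apply (H) with $E=T^*M\otimes L^n\otimes G^k$, $\psi=\varepsilon W$ and $\gamma=\varepsilon\Theta_t$. We obtain a $Q$-valued $(1,0)$-form $v$ with $\bar\partial v=is\Theta_t$ and
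$$\int|v|^2e^{-\varepsilon W}\le\frac1\varepsilon\int|s|^2\tau_te^{-\varepsilon W}\le\frac{2^n}{b^2}\int|s|^2\,\varepsilon We^{-\varepsilon W}.\tag{8}$$

By (5), along a subsequence $W/\sqrt t$ converges locally uniformly to a constant $\ell\ge0$. Dominated convergence in (8) gives, for every $R$,
$$\limsup_t\int_{B_R}|v|^2\le2^n\ell\|s\|_2^2/b.$$
Letting $b\to\infty$ diagonally, we obtain $t_j\to\infty$ and solutions $v_j\to0$ in $L^2_{\rm loc}$. The forms
$$\alpha_j=-\partial w_{t_j}+v_j/s$$
are meromorphic, and $s_Zs\,\alpha_j$ is holomorphic.

*Step 2: the forms $\alpha_j$, for all $D$ and $j$, span a finite-dimensional space $\mathcal W$ of rational forms.* Replace $L$ by $\widehat L$ in $Q$. This makes $Q$ moderate and decreases norms.

The weight $\psi_j=\varepsilon_jW_j$ used for $v_j$ is nonnegative. Its Hessian satisfies
$$dd^c\psi_j\le(\Xi^{D,j})_1,\qquad\Xi^{D,j}:=\varepsilon_j(\Theta_{t_j-1}+\Theta_{2t_j-1}),$$
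and $\deg\Xi^{D,j}\le2\varepsilon_j\deg\Xi$. There are countably many pairs $(D,j)$, and each $t_j$ may be taken as large as we like. We can therefore arrange that the sum of all the $\varepsilon_j$, over all $D$ and $j$, is at most 1.

Take any finite collection of the forms, and multiply the metric of $Q$ by the product of their factors $e^{-\psi_j}$. The resulting bundle is moderate, with a degree bound independent of the collection. Each $v_j$ in the collection is $L^2$ for this metric. The heat kernel gradient bound and (6) give $\int_{B_R}|\nabla w_t|\le C_tR^{2n}$.

Thus the sections $s_Zs\,\alpha_j$ have polynomial growth with a fixed exponent. Lemma 3 bounds the dimension of their span independently of the collection. They are rational by (R).

*Step 3: an exact solution.* Let $f$ define $D$ near a small closed coordinate ball $\overline{U'}$. The smooth function $w_{t_j}+\log|f|^2$ is a potential for $\Theta_{t_j}$, which tends to zero smoothly. So on $U'$ it equals $p_j+e_j$, with $p_j$ pluriharmonic and $e_j\to0$ in $C^1$. Hence
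$$s(\alpha_j-df/f+\partial p_j)=v_j-s\,\partial e_j\longrightarrow0.\tag{9}$$
These sections are holomorphic, so the convergence is locally uniform.

Let $\mathcal F_{U'}$ be the Fréchet space of holomorphic sections of $T^*M\otimes Q$ on $U'$. The products of $s$ with closed holomorphic 1-forms form a closed subspace $\mathcal Z_{U'}$.

Consider the affine space of those $\alpha\in\mathcal W$ for which every $s(\alpha-df/f)$ is holomorphic. Map it to the Hausdorff space $\prod_{U'}\mathcal F_{U'}/\mathcal Z_{U'}$ by taking the classes of these sections. The image is a finite-dimensional affine subspace, so it is closed. By (9), it contains zero.

We obtain a closed form $\alpha_D\in\mathcal W$ such that $\alpha_D-df/f$ is everywhere locally holomorphic. Residues show that the forms $\alpha_D$ are linearly independent. So $Z$ has finitely many components.

*Step 4: a defining function.* Regard $\alpha_D$ as a rational form on $X$, with polar set $Z'$. Since $b_1(X)=0$, the space $H^1(X\setminus Z',\mathbb Q)$ is spanned by the classes $dg/(2\pi ig)$ of units $g$ on $X\setminus Z'$.

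Compose the periods of $\alpha_D/2\pi i$ with a $\mathbb Q$-linear projection $\mathbb C\to\mathbb Q$. The result is the period map of $dg/(2\pi i m g)$ for some $g\in\mathcal K$ and $m\ge1$. Evaluating on small loops around prime divisors of $M$ gives $\operatorname{div}_Mg=mD$.

Since $M$ is simply connected, $g=p^m$ with $p$ holomorphic. If $g=s'/s''$, then $|ps''|^m=|s'||s''|^{m-1}$. Thus $ps''$ is moderate and $p\in A$. ∎

**Corollary 6.** The ring $A$ is factorial, has fraction field $\mathcal K$, and has only constant units.

*Proof.* By the root argument in Step 4, a nowhere vanishing element of $A$ has roots of all orders in $\mathcal K$. Its divisor on $X$ is then zero, so it is constant. By Proposition 5, every element of $\mathcal K^*$ is a constant times a finite product of integer powers of defining functions of prime divisors. ∎

## 6. Affine charts

We use the one-point extension theorem of Chen–Wu–Wang [CWW, Theorem 1.3].

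**(OT)** Let $\Omega\subset\mathbb C^n$ be a bounded domain carrying a complete Kähler metric. Let $u$ be plurisubharmonic on $\Omega$, and let $x\in\Omega$. There is $g\in\mathcal O(\Omega)$ with $|g(x)|^2=e^{u(x)}$ and $\int_\Omega|g|^2e^{-u}d\lambda\le C(n,\operatorname{diam}\Omega)$. Here $d\lambda$ is Lebesgue measure.

For $q\in A$, write $M_q=\{q\ne0\}$.

**Proposition 7.** Every $x_0\in M$ lies in some $M_q$ that is a smooth affine variety with coordinate ring $A[1/q]$.

*Proof.* By Corollary 6, an element of $\mathcal K$ holomorphic at $x_0$ is a quotient of elements of $A$ whose denominator does not vanish at $x_0$. So we can choose $\pi=(f_1,\dots,f_n)\in A^n$ giving coordinates at $x_0$. Put
$$\sigma=df_1\wedge\dots\wedge df_n,\qquad\varphi=\log(1+|\pi|^2),\qquad u=\log(1+|\sigma|^2).$$
Both $\varphi$ and $u$ are plurisubharmonic. Write $f_i=s_i/s_0$. Then $|s_0|^2e^\varphi$ and $|s_0|^{4n}e^u$ are polynomially bounded. By Proposition 5, $\operatorname{div}\sigma=\operatorname{div}J$ for some $J\in A$.

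*Step 1: two finite families.* Let $\mathcal H$ be the Hilbert space of holomorphic $n$-forms $\eta$ with
$$\int|\eta|^2e^{-u-(n+1)\varphi}<\infty.$$
The sections $s_0^{3n+1}\eta$ are moderate with a fixed exponent. Hence $\dim\mathcal H<\infty$, and $J\eta/\sigma\in A$.

Put $m=n+1$. By (3) and (H), there are holomorphic sections $\xi_a$ of $K\otimes(TM\otimes L)^{\otimes m}$ that form a basis at $x_0$ and satisfy $\int|\xi_a|^2e^{-k\varphi}<\infty$ for some $k$. Expand them in the frame
$$\partial_{i_1}\otimes\dots\otimes\partial_{i_m}\otimes\sigma^{1-m},\qquad\partial_i=\partial/\partial f_i.$$
The coefficients are holomorphic on $M$, and they become moderate after multiplication by a power of $s_0$. So they lie in $A$. Let $\delta\in A$ be the determinant of the coefficient matrix.

*Step 2: an open embedding.* Choose a normal, finitely generated subalgebra $A_0\subset A$ with fraction field $\mathcal K$. We require it to contain the $f_i$, $J$, all $J\eta/\sigma$, and the coefficients above. Let $F:M\to Y=\operatorname{Spec}A_0$ be the induced map.

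On $M_J$, the map $F$ is an immersion into a normal $n$-fold, hence a local biholomorphism. Every element of $\mathcal K$ is a rational function of $F$, and $\mathcal K$ separates points. So $F$ is injective on $M_J$.

Choose a multiple $q\in A_0$ of $J\delta$, with $q(x_0)\neq0$, such that $Y_q$ is smooth and $\pi$ is étale on it. We identify $M_q=F^{-1}(Y_q)$ with an open subset of $Y_q$.

Suppose this subset has a boundary point $y\in Y_q$. Let $\mathbb B\Subset Y_q$ be a ball centred at $y$ in the coordinates $\pi$. Let $\mathbb B'=\frac14\mathbb B$.

*Step 3: $u$ is bounded on $M_q\cap\mathbb B'$.* Take $x$ in this set, and let $\Omega$ be its component in $M_q\cap\mathbb B$. The sum of $\omega$ and a complete Kähler metric on $\mathbb B$ is complete on $\Omega$. Take $g$ from (OT).

Fix $\chi\in C_c^\infty(\mathbb B)$ equal to 1 on $\frac12\mathbb B$. The form $\chi g\sigma$ extends smoothly by zero from $\Omega$ to $M$. Solve $\bar\partial v=\bar\partial(\chi g\sigma)$ by (H), with
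$$\psi=u+\varphi+n\log|\pi-\pi(x)|^2,\qquad\gamma=dd^c\varphi.$$
The source integral is bounded independently of $x$, because $|\sigma|^2dV$ is a constant multiple of $d\lambda$. The singular weight forces $v(x)=0$.

Thus $\eta=\chi g\sigma-v$ lies in a fixed bounded subset of $\mathcal H$, and $|\eta/\sigma|^2(x)=e^{u(x)}$. The quotients $\eta/\sigma$ belong to a finite-dimensional space of regular functions on $Y_q$. They are therefore uniformly bounded on $\mathbb B'$, and so is $u$.

*Step 4: completeness excludes the boundary point.* On $M_q\cap\mathbb B'$ we now have $|\sigma|\le C$. Since $\delta$ is invertible on $Y_q$, it follows there that
$$d\lambda\le C\,dV,\qquad|\partial_i|^{2m}\le C\sum_a|\xi_a|^2.$$
Hence the Euclidean gradient of $r$ lies in $L^{2m}(M_q\cap\mathbb B',d\lambda)$.

Take a point of $M_q$ close to $y$, and the largest Euclidean ball about it contained in $M_q$. This ball lies in $\mathbb B'$ and has a boundary point $y'\notin M_q$. Since $2m>2n$, Morrey's inequality shows that $r$ is bounded on the ball. By completeness, a sequence in the ball tending to $y'$ has a limit point in $M$. That point maps to $y'$, a contradiction.

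As $Y_q$ is connected, $M_q=Y_q$. A rational function that is holomorphic on a smooth variety is regular, so the coordinate ring is $A[1/q]$. ∎

A finite union of these charts is a smooth quasi-affine variety. Indeed, choose a finitely generated $A_0\subset A$, containing each of the finitely many $q$, with $A_0[1/q]=A[1/q]$. The union is then Zariski open in $\operatorname{Spec}A_0$.

**Proposition 8.** If $b_{2c}(M)<\infty$ for $4\le2c\le n$, then finitely many charts cover $M$.

*Proof.* We use induction on codimension, as in [D2]. Let $M'$ be a nonempty finite union of charts whose complement has codimension at least $c$. Let $S_j$ be the components of the complement that have codimension exactly $c$. It suffices to show that there are finitely many $S_j$. Adding a chart that meets each of them then raises the codimension.

For $c=1$, use Proposition 5. For $c\ge2$, consider the exact sequence, with rational coefficients,
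$$H^{2c-1}(M')\longrightarrow H^{2c}(M,M')=\prod_j\mathbb Q[S_j]\longrightarrow H^{2c}(M).$$
The first term is finite-dimensional. If $2c\le n$, so is the last, and we are done.

If $2c>n$, we show that each $[S_j]$ maps to zero, which also suffices. Every compact cycle lies in a finite union $M''$ of charts, so we may work on $M''$. Embed $M''$ as a Zariski open subset of an affine variety $Y$. Take a projective resolution $\widetilde Y\to Y$ that is an isomorphism over the smooth locus.

The cycle $S_j\cap M''$ is algebraic, so its class comes from $H^{2c}(\widetilde Y)$. By the decomposition theorem, the restriction $H^{2c}(\widetilde Y)\to H^{2c}(M'')$ factors through the intersection cohomology $IH^{2c}(Y)$, since the other summands are supported on the singular locus. Artin's vanishing theorem gives $IH^k(Y)=0$ for $k>n$, because $Y$ is affine. For both results see [BBD]. ∎

## 7. Proofs of the theorems

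Now let $M$ be any complete Kähler manifold with $BK\ge0$. Its de Rham decomposition is
$$\widetilde M=\mathbb C^l\times M_1\times\dots\times M_k,$$
with each $M_i$ irreducible and nonflat. The compact factors are biholomorphic to Hermitian symmetric spaces [M1], so they are projective. Sections 2–6 apply to the noncompact factors.

### Proof of Theorem B

Consider a noncompact factor $M_i$, of dimension $d$. By (H) and Lemma 3, the space of $L^2$ holomorphic sections of $K\otimes\widehat L^j$ is nonzero for large $j$ and has dimension $O(j^d)$.

Its Bergman function, the sum of $|s_a|^2$ over an orthonormal basis, is integrable and invariant under holomorphic isometries. An unbounded orbit would give infinitely many disjoint balls carrying the same positive integral. So the holomorphic isometry group of $M_i$ is compact. The same then holds for $M_1\times\dots\times M_k$.

We conclude as Cheeger and Gromoll do in the compact case. The projection of $\pi_1(M)$ to $\operatorname{Isom}(\mathbb C^l)$ has finite kernel and discrete image. By Bieberbach's theorem, the image is finitely generated and virtually abelian. Hence so is $\pi_1(M)$. If $\rho>0$ somewhere, then $l=0$ and $\pi_1(M)$ is finite.

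Next let $\beta_j$ be the Bergman function of $K\otimes L^j$ on $M_i$. Its $L^2$ sections are also $L^2$ for $K\otimes\widehat L^j$, so $\int\beta_j=O(j^d)$. The Bergman asymptotics for semipositive line bundles on complete Kähler manifolds [HM] give
$$j^{-d}\beta_j\,dV\longrightarrow\frac{\rho^d}{(2\pi)^dd!}$$
wherever $\rho>0$. Elsewhere $\rho^d=0$. Fatou's lemma gives $\int_{M_i}\rho^d<\infty$. Taking products gives $\int_M\rho^n\le\int_{\widetilde M}\rho^n<\infty$. ∎

### Proof of Theorem A

A quasi-projective variety and its finite covers have finite Betti numbers. This proves necessity.

Conversely, $(*)$ passes to each factor, since each is a retract of $\widetilde M$. By Proposition 8, the noncompact $M_i$ are quasi-affine. So $\widetilde M$ is quasi-projective.

The notion of finite degree does not depend on the base point. Indeed, (1) gives $\tau_s(x)\le C_{x,y}\tau_{s+1}(y)$ for $s\ge1$, and this applies to both $\Theta$ and $\rho$. Holomorphic isometries between noncompact factors therefore preserve the rings $A$, and so are algebraic. Those between compact factors are algebraic by Chow's theorem.

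If $\rho>0$ somewhere, $M$ is thus the quotient of a quasi-projective variety by a finite group of algebraic automorphisms. Hence $M$ is quasi-projective.

In case 1, nonnegative sectional curvature implies $BK\ge0$, and the soul theorem gives $(*)$. In case 2, condition $(*)$ is empty. In case 3, it holds because $\widetilde M\to M$ is a finite cover. ∎

### Proof of Theorem C

The compact case follows from [M1]. A simply connected complete Riemann surface of nonnegative curvature is $\mathbb C$ or $\mathbb P^1$, which settles the reducible and flat cases. So assume that $M$ satisfies the hypotheses of §2, with $n=2$.

By Proposition 8, $M$ is quasi-affine, with ring of regular functions $A$. For a normal quasi-affine surface, this ring is finitely generated [Z]. Put $Y=\operatorname{Spec}A$.

Every irreducible curve in $Y$ is defined by a prime element of $A$, so it meets $M$. Hence $Y\setminus M$ is finite. If it were nonempty, $M$ would have at least two ends and would split by the Cheeger–Gromoll theorem. Therefore $M=Y$.

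We claim that $M$ has logarithmic Kodaira dimension $-\infty$. Take a closed embedding $f:M\to\mathbb C^N$ by elements of $A$, and put $\varphi=\log(1+|f|^2)$. By (7), $P_t\varphi(o)=O(\mu(t))$.

Suppose $\eta\ne0$ is a logarithmic $m$-canonical form on a normal crossing compactification. Put $v=\log|\eta|^{2/m}$, so that $dd^cv\ge\rho$. For each $\varepsilon>0$, the function $e^{-\varepsilon\varphi}$ vanishes to positive order along the boundary. Hence $\int e^{v-\varepsilon\varphi}dV<\infty$, and in particular $v^+$ has polynomial growth. By (2) and Jensen's inequality,
$$\mu(t)\le P_tv(o)+O(1)\le\varepsilon P_t\varphi(o)+O(1).$$
For small $\varepsilon$, this contradicts $\mu(t)\to\infty$. The claim follows.

By the theorem of Fujita and Miyanishi–Sugie [F, MS], a smooth affine surface with factorial coordinate ring, constant units and logarithmic Kodaira dimension $-\infty$ is $\mathbb C^2$. Corollary 6 supplies the first two hypotheses. ∎
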